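\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\p}{\mathrm{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}

\begin{document}

\title[One force--one solution principle for directed polymers]
{One force--one solution principle and Gibbs measures for directed polymers in weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the one force--one solution principle for the lattice stochastic heat equation in dimension $d\ge3$, at every inverse temperature below the critical one. It holds on a single event of full probability for all subcritical slopes and all data with such a slope. In the corresponding directions we identify the Martin boundary of the directed polymer, classify its Gibbs measures, and exclude bi-infinite polymers. In particular, the exceptional slopes known in dimension one do not occur there.
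\end{abstract}

\maketitle

\section{Introduction}

A basic question about a randomly forced heat equation is how much of its initial condition a solution remembers. Bakhtin and Khanin \cite{BK} conjectured that, in every dimension, only the average slope of its logarithm survives. For each slope there should be exactly one global solution, up to normalisation, and it should attract all data with that slope. This is the \emph{one force--one solution principle}. For directed polymers it is tied to two other questions: whether an infinite polymer is determined by its velocity, and whether bi-infinite polymers exist. In one space dimension, uniqueness for a fixed slope was proved by Bakhtin and Li \cite{BL} in continuous space, and by Janjigian and Rassoul-Agha \cite{JR} on the lattice under a regularity hypothesis on the free energy. For the inverse-gamma polymer, Bates et al.\ \cite{BFS} showed that uniqueness fails on a random dense set of slopes, and Busani and Sepp\"al\"ainen \cite{BS} excluded nontrivial bi-infinite polymers. All these proofs use the ordering of paths in the plane.

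Much less is known in higher dimensions. Global solutions and Gibbs measures have been constructed in great generality \cite{GJR}, but the construction does not give uniqueness. For $d\ge3$ and small inverse temperature $\beta$, Sinai \cite{Si} and Kifer \cite{Ki} obtained the solution of slope zero by $L^2$ methods. In the same regime, Hurth et al.\ \cite{HKNN,HKN} extended Sinai's factorisation of the point-to-point partition function to sub-ballistic endpoints. Such a formula gives attraction in probability for a given datum whose logarithm is $O(|x|^{1-\epsilon})$ (cf.\ \cite{NL}). Beyond the $L^2$ regime, the factorisation was proved by Junk \cite{Ju} under a moment hypothesis, and very recently by Junk and Lacoin \cite{JL2} in the whole weak disorder phase. These are approximations in $L^p$ for one endpoint at a time. To treat all solutions, or all Gibbs measures, one has to control every endpoint in a space-time cone at once. The partition functions have heavy tails, and the error probabilities for single endpoints are in general far too large to be summed.

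In this paper we settle the lattice form of the conjecture for every slope $\theta$ such that $\beta$ is below the critical value for $\theta$. Theorem \ref{thm:ratio} is a quenched ratio limit theorem of Ney--Spitzer type \cite{NS}, valid for all these slopes simultaneously. From it we deduce the one force--one solution principle (Theorem \ref{thm:1f1s}), the classification of Gibbs measures (Theorem \ref{thm:gibbs}) and the absence of bi-infinite polymers (Theorem \ref{thm:bi}). To our knowledge these statements are new even for small $\beta$.

Our starting point is the method by which Palau and Yang \cite{PY} proved laws of large numbers for superprocesses without second moments. They write a linear functional as its mean plus a stochastic integral, estimate pieces of the integral in $L^p$, $p\le2$, by the Burkholder--Davis--Gundy inequality, and apply the Borel--Cantelli lemma. We use such a representation to show that the polymer transfer operator over a long time interval is close to an operator of rank one. The error is only a small negative power of the length of the interval. The new step is to apply this to \emph{signed} solutions: the mass that carries the wrong sign loses such a power in each of many successive intervals, so it decays faster than every power. A union bound over all endpoints then becomes possible.

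Section \ref{sec:prelim} introduces the model. The results and some examples are stated in Section \ref{sec:main}. Section \ref{sec:rep} contains the representation and the moment estimates that follow from it, and Section \ref{sec:proofs} contains the proofs of the theorems.

\section{Preliminaries}\label{sec:prelim}

Fix $d\ge3$. Points of $\Z\times\Z^d$ are written $y=(m,a)$ or $z=(n,x)$, with time as the first coordinate, and $0$ is the origin. The Euclidean norm is $|\cdot|$. For a function $f$ on $\Z^d$ we put $|f|_1:=\sum_x|f(x)|$ and $f^+:=\max\{f,0\}$. For a positive random variable $Y$ and a real $r\ne0$ we put $\|Y\|_r:=(\E Y^r)^{1/r}$. The letters $c,C$ denote deterministic positive constants which may change from line to line.

\subsection{Spatial motion}

Let $q$ be a probability on $\Z^d$. We assume throughout that
\begin{equation}\tag{\textbf{A1}}\label{A1}
\text{the support $\mathcal S$ of $q$ is finite, and $\mathcal S-\mathcal S$ generates the group $\Z^d$.}
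\end{equation}
The simple random walk is covered after a change of coordinates (Example \ref{eg:srw}). For $\theta\in\R^d$ define
\[
\varphi(\theta):=\log\sum_xq(x)\e^{\theta\cdot x},\qquad v(\theta):=\nabla\varphi(\theta),\qquad
e_\theta(n,x):=\e^{\theta\cdot x-n\varphi(\theta)}.
\]
The map $v$ is a diffeomorphism from $\R^d$ onto the interior of the convex hull of $\mathcal S$. Let $q_n$ be the $n$-th convolution power of $q$. Then $q_n^\theta(x):=q_n(x)e_\theta(n,x)$ is the $n$-step law of a walk with drift $v(\theta)$. The following classical estimates hold for large $n$, uniformly for $\theta$ in a compact set, with $v=v(\theta)$:
\begin{gather}
\sup_xq_n^\theta(x)\le Cn^{-d/2},\qquad \sum_{|x-nv|>r}q^\theta_n(x)\le C\e^{-cr^2/n};\label{eq:up}\\
q_n^\theta(x)\ge cn^{-d/2}\e^{-C|x-nv|^2/n}\quad\text{if }|x-nv|\le n^{2/3};\label{eq:low}\\
q_n^\theta(x')=(1+o(1))\,q_n^\theta(x)\quad\text{if }|x-nv|\le\sqrt n\log n,\ \ |x'-x|\le\sqrt n/\log^2n.\label{eq:flat}
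\end{gather}
The tail bound is Hoeffding's inequality. The others follow from the local limit theorem. For the last two, apply it to the tilted walk with drift $x/n$. This gives $q_n^\theta(x)=(1+o(1))\chi(x/n)n^{-d/2}\e^{-nI_\theta(x/n)}$, where $\chi$ is positive and continuous, and the rate function $I_\theta$ is smooth with $I_\theta(v)=0$ and $\nabla I_\theta(v)=0$.

\subsection{Polymers, global solutions and Gibbs measures}

Let $\{\eta(z):z\in\Z\times\Z^d\}$ be independent and identically distributed under $\p$. We assume throughout that
\begin{equation}\tag{\textbf{A2}}\label{A2}
\text{$\eta(0)$ is not a.s.\ constant, and $\E\,\e^{b\eta(0)}<\infty$ for all $b\in\R$.}
\end{equation}
Put $\omega_b(z):=\e^{b\eta(z)}/\E\,\e^{b\eta(0)}$. We fix $\beta>0$ and write $\omega=\omega_\beta$. The \emph{weight} of a path $(S_m,\dots,S_n)$ is
\[
\prod_{k=m+1}^nq(S_k-S_{k-1})\,\omega(k,S_k).
\]
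For $y=(m,a)$ and $z=(n,x)$ with $m\le n$, the partition function $Z(y,z)$ is the total weight of the paths with $S_m=a$ and $S_n=x$. When it is positive, the normalised weights define the polymer measure $Q_{y,z}$. The \emph{Martin kernel} is
\[
R(y,z):=Z(y,z)/Z(0,z).
\]

A \emph{global solution} is a function $H$ on $\Z\times\Z^d$ such that
\begin{equation}\label{eq:she}
H(m,a)=\sum_xq(x-a)\,\omega(m+1,x)H(m+1,x)\qquad\text{for all }(m,a).
\end{equation}
This is the lattice stochastic heat equation, with time running backwards. Its solution with datum $f$ at time $N$ is
\[
U_Nf(y):=\sum_xZ(y,(N,x))f(x).
\]

A \emph{Gibbs measure} is a probability on paths $(S_n)_{n\ge0}$, with $S_0=0$ and steps in $\mathcal S$, under which the law of $(S_0,\dots,S_n)$ given $(S_k)_{k\ge n}$ is $Q_{0,(n,S_n)}$ for every $n$. A \emph{bi-infinite Gibbs measure} is a probability on paths $(S_n)_{n\in\Z}$, with steps in $\mathcal S$, under which the law of $(S_{-n},\dots,S_n)$ given $(S_k)_{|k|\ge n}$ is $Q_{(-n,S_{-n}),(n,S_n)}$ for every $n\ge1$. A strictly positive global solution $H$ defines a Gibbs measure, namely the Markov chain that moves from $(m,a)$ to $(m+1,x)$ with probability
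\begin{equation}\label{eq:doob}
q(x-a)\,\omega(m+1,x)H(m+1,x)/H(m,a).
\end{equation}

\subsection{Tilted partition functions and weak disorder}

Define
\[
Z^\theta(y,z):=Z(y,z)e_\theta(z-y),\qquad W_n^\theta(y):=\sum_xZ^\theta(y,(n,x)),\qquad W_n^\theta:=W_n^\theta(0).
\]
Then $\E Z^\theta(y,z)=q^\theta_{n-m}(x-a)$, and $W_n^\theta(y)$ is a positive martingale in $n$ with mean one. By the zero--one law its limit $W_\infty^\theta(y)$ is either a.s.\ positive or a.s.\ zero. In the first case we say that \emph{weak disorder holds at $(\beta,\theta)$}. The sets of \emph{subcritical slopes} and of their velocities are
\[
\U:=\{\theta\in\R^d:\text{weak disorder holds at $(\beta',\theta)$ for some }\beta'>\beta\},\qquad\V:=v(\U).
\]
We use one result from the polymer literature. It is due to Junk and Lacoin, who prove it for general reference walks \cite[Section 2.7]{JL1}.

\begin{theorem}[\cite{JL1}]\label{thm:JL}
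If weak disorder holds at $(\beta,\theta)$, then $\sup_n\E(W_n^\theta)^p<\infty$ for every $p\in[1,1+2/d)$.
\end{theorem}

\section{Main results and examples}\label{sec:main}

\subsection{Statements of the main results}

The sets $\U$ and $\V$ are open (Proposition \ref{prop:mom} below). In each of the following theorems there is one exceptional null set, which does not depend on the slope, the datum, the solution or the measure. We begin with the limits of the Martin kernel.

\begin{theorem}[Ratio limit theorem]\label{thm:ratio}
Almost surely there is a family $\{H_\theta:\theta\in\U\}$ of strictly positive global solutions, continuous in $\theta$ and with $H_\theta(0)=1$, that has the following properties.
\begin{enumerate}
\item[(i)] If $\theta\in\U$, $n_k\to\infty$ and $x_k/n_k\to v(\theta)$, then $R(y,(n_k,x_k))\to H_\theta(y)$ for every $y$.
\item[(ii)] For every compact $\Theta\subset\U$ there is a constant $C$ such that, for all but finitely many $y$,
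\[
|y|^{-C}\le H_\theta(y)/e_\theta(y)\le|y|^C\qquad\text{for all }\theta\in\Theta.
\]
\end{enumerate}
\end{theorem}

By (ii), $\log H_\theta$ has slope $\theta$. The next theorem says that $H_\theta$ is the only such solution, and that it attracts all data with this slope.

\begin{theorem}[One force--one solution principle]\label{thm:1f1s}
Almost surely, the following hold for every $\theta\in\U$.
\begin{enumerate}
\item[(i)] If $f:\Z^d\to(0,\infty)$ satisfies $\log f(x)=\theta\cdot x+o(|x|)$ as $|x|\to\infty$, then
\[
\lim_{N\to\infty}\frac{U_Nf(y)}{U_Nf(0)}=H_\theta(y)\qquad\text{for every }y.
\]
\item[(ii)] If $H\ge0$ is a global solution and $H(0,x)\le\e^{\theta\cdot x+o(|x|)}$ as $|x|\to\infty$, then $H=H(0)H_\theta$.
\end{enumerate}
\end{theorem}

Taking $f(x)=\e^{\theta\cdot x}$ in (i) gives
\begin{equation}\label{eq:ident}
H_\theta(y)=e_\theta(y)\lim_{N\to\infty}W_N^\theta(y)/W_N^\theta(0).
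\end{equation}
Let $\mu_\theta$ be the Gibbs measure defined by \eqref{eq:doob} with $H=H_\theta$.

\begin{theorem}[Classification of Gibbs measures]\label{thm:gibbs}
Almost surely, the following hold.
\begin{enumerate}
\item[(i)] For every $\theta\in\U$, $\mu_\theta$ is the unique Gibbs measure under which $S_n/n\to v(\theta)$ a.s.
\item[(ii)] Let $\nu$ be any Gibbs measure, and let $\mathcal E$ be the event that $S_n/n$ has a limit point in $\V$. Then $S_n/n$ converges $\nu$-a.s.\ on $\mathcal E$, and
\[
\nu(\,\cdot\,\cap\mathcal E)=\int_\V\mu_{v^{-1}(w)}(\cdot)\ \nu\big(\lim S_n/n\in\mathrm dw\big).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Absence of bi-infinite polymers]\label{thm:bi}
Almost surely, every bi-infinite Gibbs measure gives probability zero to the event that both $\lim_{n\to+\infty}S_n/n$ and $\lim_{n\to-\infty}S_n/n$ exist and belong to $\V$.
\end{theorem}

\begin{remark}
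Theorem \ref{thm:1f1s}(ii) requires no stationarity or measurability of $H$, and only an upper bound at one time. The term $o(|x|)$ cannot be replaced by $\epsilon|x|$ for any $\epsilon>0$, as $H_{\theta'}$ with $\theta'$ close to $\theta$ shows. We prove nothing about slopes outside $\U$. In particular, the critical temperature and the strong disorder phase are not treated.
\end{remark}

\subsection{Examples}

\begin{example}\label{eg:srw}
Let $q$ be the step law of the simple random walk. Equation \eqref{eq:she} splits into two independent equations according to the parity of $n+x_1+\dots+x_d$, and we consider the even one. Let $A$ be a linear isomorphism from $\{x\in\Z^d:\sum_ix_i\text{ even}\}$ onto $\Z^d$. The map $(n,x)\mapsto(n,A(x-(n,0,\dots,0)))$ turns the model into one that satisfies \eqref{A1}. There is a critical value $\beta_c\in(0,\infty]$ such that weak disorder holds at $(\beta,0)$ for $\beta<\beta_c$ and fails for $\beta>\beta_c$ \cite{CY}. Hence $\U$ is a neighbourhood of $0$ for \emph{every} $\beta<\beta_c$. In particular, for these $\beta$, every nonnegative global solution of subexponential growth at time $0$ is a multiple of $W_\infty^0(\cdot)$. Moreover, the infinite-volume polymer measure of Comets and Yoshida \cite{CY} is the only Gibbs measure with zero velocity.
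\end{example}

\begin{example}
Let $\pi(\theta)$ be the probability that two independent walks with step law $q_1^\theta$, started together, ever meet again. The usual second moment computation gives $\theta\in\U$ whenever $\pi(\theta)\,\E\,\omega(0)^2<1$. By \eqref{eq:up}, $\pi$ is bounded away from $1$ on compact sets. So any compact set of slopes lies in $\U$ when $\beta$ is small. This applies, for instance, to up-right paths in $\Z^{d+1}$, for which $\mathcal S$ consists of $0$ and the $d$ coordinate vectors.
\end{example}

\section{Martingale representation and moments of partition functions}\label{sec:rep}

\subsection{A representation for partition functions}

Let $p\in(1+2/d,2]$ and $\gamma:=d(p-1)/2>1$. For an interval $I$ of times, let $Z_I^\theta$ denote $Z^\theta$ with the variables $\omega(k,\cdot)$, $k\in I$, replaced by $1$. Put
\[
\rho_n:=\sum_x\E\,Z^\theta(0,(n,x))^p,\qquad\rho_{i,l}:=\sum_x\E\,Z^\theta_{(0,i]}(0,(i+l,x))^p.
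\]
The next lemma is the analogue for polymers of the stochastic integral representation and the $L^p$ estimates in \cite{PY}.

\begin{lemma}\label{lem:rep}
There is a constant $C_0$, independent of $\theta$, such that for $0\le j\le j'\le n$,
\begin{gather}
\sum_x\E\big|Z^\theta(0,(n,x))-Z^\theta_{(j,j']}(0,(n,x))\big|^p\le C_0\sum_{k=j+1}^{j'}\rho_k\,\rho_{j'-k,\,n-j'},\label{eq:bdg}\\
\E|W_n^\theta-1|^p\le C_0\sum_{k=1}^n\rho_k.\label{eq:bdgW}
\end{gather}
Moreover, for $l\ge1$ and uniformly for $\theta$ in a compact set,
\begin{equation}\label{eq:young}
\rho_{i,l}\le\min\big\{\rho_{i+l},\ \rho_l,\ C(i+1)^{-\gamma}\,\E(W_l^\theta)^p\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Restoring the environment one time layer after another, we obtain
\[
Z^\theta(0,z)=Z^\theta_{(j,j']}(0,z)+\sum_{k=j+1}^{j'}\sum_u\frac{Z^\theta(0,(k,u))}{\omega(k,u)}\;Z^\theta_{(k,j']}((k,u),z)\;\big(\omega(k,u)-1\big).
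\]
The three factors of a summand depend on the environment before time $k$, after time $j'$, and at $(k,u)$, respectively. So they are independent. Reveal first the environment at times outside $(j,j']$, and then the finitely many relevant sites $(k,u)$ in lexicographic order. The summands $D_i$ are then martingale differences. The Burkholder--Davis--Gundy inequality and $p\le2$ give
\[
\E\Big|\sum D_i\Big|^p\le C\,\E\Big(\sum D_i^2\Big)^{p/2}\le C\sum\E|D_i|^p.
\]
Summing over $x$ gives \eqref{eq:bdg}. The same argument without the middle factor gives \eqref{eq:bdgW}.

The first bound in \eqref{eq:young} is the conditional Jensen inequality. For the other two, let $F(u):=Z^\theta((0,u),(l,0))$. By translation invariance,
\[
\rho_{i,l}=\E\sum_x\Big(\sum_uq_i^\theta(u)F(u-x)\Big)^p.
\]
By Young's inequality this is at most $\E\sum_uF(u)^p=\rho_l$, and also at most $\E|F|_1^p\sum_uq_i^\theta(u)^p$. The last sum is at most $C(i+1)^{-\gamma}$ by \eqref{eq:up}. Reversing paths shows that $|F|_1$ is $\omega(l,0)$ times an independent copy of $W_{l-1}^\theta$. Hence $\E|F|_1^p\le C\,\E(W_l^\theta)^p$.
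\end{proof}

Near $\theta_0=0$, and for the simple random walk, bounds of the following kind were obtained by Junk \cite{Ju} by a different method.

\begin{lemma}\label{lem:renewal}
Suppose that $\sup_n\E(W_n^{\theta_0})^p<\infty$. Then $\rho_n\le Cn^{-\gamma}$ and $\E(W_n^\theta)^p\le C$ for all $n\ge1$ and all $\theta$ in a neighbourhood of $\theta_0$.
\end{lemma}

\begin{proof}
We first show that $\rho_l\to0$ when $\theta=\theta_0$. Let $F_l(u):=Z^{\theta_0}(0,(l,u))/\omega(l,u)$. Then $|F_l|_1=W_{l-1}^{\theta_0}$ and
\[
W_l^{\theta_0}-W_{l-1}^{\theta_0}=\sum_uF_l(u)(\omega(l,u)-1).
\]
Condition on the environment before time $l$ and on the value of $\omega(l,\cdot)$ at a maximiser of $F_l$. Jensen's inequality gives $\E\max F_l^p\le C\,\E|W_l^{\theta_0}-W_{l-1}^{\theta_0}|^p$, which tends to $0$ because the martingale converges in $L^p$. By H\"older's inequality, $\rho_l\le C\,\E[(\max F_l)^{p-1}W_{l-1}^{\theta_0}]\to0$.

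Let $\epsilon>0$. Choose $l\ge1$ such that $\rho_l<\epsilon$ at $\theta_0$. For this fixed $l$, continuity gives a neighbourhood of $\theta_0$, of radius at most one, on which $\rho_l<\epsilon$ and $\E(W_l^\theta)^p\le1+\sup_n\E(W_n^{\theta_0})^p$. On this neighbourhood, \eqref{eq:young} and \eqref{eq:bdg} with $(j,j']=(0,n-l]$ give
\begin{equation}\label{eq:renew}
\rho_n\le\sum_{k=l}^nb_k\,\rho_{n-k}\quad\text{for }n>l,\qquad b_k:=C_1\min\{\epsilon,(k-l+1)^{-\gamma}\}.
\end{equation}
Here $\rho_0=1$, and $C_1$ depends on neither $\epsilon$ nor $l$. Since $\gamma>1$, we may take $\epsilon$ so small that $\sum_{k\ge l}b_k\le2^{-\gamma-1}$.

The numbers $\rho_0,\dots,\rho_l$ are bounded on the neighbourhood, so summing \eqref{eq:renew} gives $\sum_n\rho_n\le C$. Now split the sum in \eqref{eq:renew} at $k=n/2$, and use $b_k\le Cn^{-\gamma}$ for $k>n/2$. This yields
\[
n^\gamma\rho_n\le\tfrac12\max_{k<n}k^\gamma\rho_k+C.
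\]
Thus $n^\gamma\rho_n$ is bounded, and \eqref{eq:bdgW} gives the bound on $W_n^\theta$.
\end{proof}

\subsection{Comparison of temperatures}

Call a polynomial \emph{admissible} if it is nonzero, has nonnegative coefficients, and has degree at most one in each variable. Every nonzero partition function is an admissible polynomial in the variables $\omega(z)$. The next lemma consists of a hypercontractive and a reverse hypercontractive inequality. The induction in its proof is the classical one of Bonami \cite{Bon} and Borell \cite{Bor}.

\begin{lemma}\label{lem:hyper}
Let $0<b<b'$ and $p_0:=1+2/d$. For all sufficiently small $\epsilon>0$ and every admissible $P$,
\begin{equation}\label{eq:hyper}
\|P(\omega_b)\|_{p_0+\epsilon}\le\|P(\omega_{b'})\|_{p_0-\epsilon},\qquad\|P(\omega_b)\|_{-\epsilon}\ge\|P(\omega_{b'})\|_\epsilon.
\end{equation}
\end{lemma}

\begin{proof}
Consider first one variable. By homogeneity we may take $P(\omega_b)=1+t(\omega_b-1)$ with $t\in[0,1]$. Since $\omega_{b'}$ is a constant multiple of $\omega_b^{b'/b}$, there is $c>0$ such that $\omega_{b'}-\omega_b$ has the sign of $\omega_b-c$. If $\psi$ is differentiable and strictly convex, then
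\[
\psi(\omega_{b'})-\psi(\omega_b)\ge\psi'(\omega_b)(\omega_{b'}-\omega_b)\ge\psi'(c)(\omega_{b'}-\omega_b),
\]
and the first inequality is strict unless $\omega_b=c$. Hence, when the expectations are finite,
\begin{equation}\label{eq:cx}
\E\psi(\omega_b)<\E\psi(\omega_{b'}).
\end{equation}

For $r\in\R$ define $\psi_r$ on $(0,\infty)$ by $\psi_r''(u)=u^{r-2}$ and $\psi_r(1)=\psi_r'(1)=0$. Put
\[
G_b(t,r):=t^{-2}\,\E\psi_r(1+t(\omega_b-1))=\E\Big[(\omega_b-1)^2\int_0^1(1-s)\big(1+st(\omega_b-1)\big)^{r-2}\mathrm ds\Big].
\]
By \eqref{A2}, the last expression is continuous on $[0,1]\times\R$. By \eqref{eq:cx} we have $G_b<G_{b'}$ everywhere, including at $t=0$. Since $u^r=1+r(u-1)+r(r-1)\psi_r(u)$,
\[
N_b(t,r):=t^{-2}\log\|1+t(\omega_b-1)\|_r=\frac{\log\big(1+r(r-1)t^2G_b(t,r)\big)}{rt^2}.
\]
This extends continuously to $[0,1]\times\R$, with value $(r-1)G_b$ where $rt=0$. Therefore $N_b(t,p_0)<N_{b'}(t,p_0)$ and $N_b(t,0)>N_{b'}(t,0)$ for all $t\in[0,1]$. By compactness, for small $\epsilon$,
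\[
N_b(\cdot,p_0+\epsilon)<N_{b'}(\cdot,p_0-\epsilon),\qquad N_b(\cdot,-\epsilon)>N_{b'}(\cdot,\epsilon).
\]
This is \eqref{eq:hyper} for one variable.

We now use induction on the number of variables, with the same $\epsilon$. Let $F$ be $P$ evaluated with $\omega_{b'}$ in its last variable and $\omega_b$ in the others. Write $\|\cdot\|_{r,1}$ for the norm over the last variable and $\|\cdot\|_{r,2}$ for the norm over the others. With $(r,r')=(p_0+\epsilon,p_0-\epsilon)$, the case of one variable, Minkowski's inequality and the induction hypothesis give, in this order,
\[
\|P(\omega_b)\|_r\le\big\|\|F\|_{r',1}\big\|_{r,2}\le\big\|\|F\|_{r,2}\big\|_{r',1}\le\|P(\omega_{b'})\|_{r'}.
\]
With $(r,r')=(-\epsilon,\epsilon)$ all three inequalities are reversed. The middle one is then the concavity of the harmonic mean, applied to $F^\epsilon$.
\end{proof}

Together with Theorem \ref{thm:JL}, the first inequality shows that the moment hypothesis of \cite{Ju} holds for all $\beta<\beta_c$. In \cite{Ju} this is proved, also by hypercontractivity, for environments with finite support.

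\begin{proposition}\label{prop:mom}
The set $\U$ is open. For every compact $\Theta\subset\U$ there are $p\in(1+2/d,2]$, $s\in(0,1)$ and $C$ such that, for $\theta\in\Theta$ and $n\ge1$,
\begin{gather}
\rho_n\le Cn^{-\gamma},\qquad\E(W_n^\theta)^p\le C,\qquad\E(W_n^\theta)^{-s}\le C,\label{eq:mom}\\
\E\,Z^\theta(0,(n,x))^{-s}\le Cq_n^\theta(x)^{-C}\qquad\text{whenever }q_n(x)>0.\label{eq:neg}
\end{gather}
\end{proposition}

\begin{proof}
Let weak disorder hold at $(\beta',\theta_0)$, and let $\beta<\beta''<\beta'$. By Theorem \ref{thm:JL} at $\beta'$ and the first inequality in \eqref{eq:hyper}, there is $p\in(p_0,2]$ such that $W_n^{\theta_0}$ is bounded in $L^p$ at both $\beta$ and $\beta''$. By Lemma \ref{lem:renewal}, applied at each of these two values, this remains true uniformly for $\theta$ near $\theta_0$. In particular, weak disorder holds at $(\beta'',\theta)$ for these $\theta$. So $\U$ is open.

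For such $\theta$, let $Y$ be $W_n^\theta$ or $Z^\theta(0,(n,x))$, and let $Y''$ be the same quantity at $\beta''$. Then $\E Y''=\E Y$ and $\E(Y'')^p\le C$. For $s\in(0,1)$, H\"older's inequality gives $\E(Y'')^s\ge c(\E Y)^{(p-s)/(p-1)}$. For small $s$, the second inequality in \eqref{eq:hyper} says that $\E Y^{-s}\le1/\E(Y'')^s$. This proves both negative moment bounds near $\theta_0$.

Cover $\Theta$ by finitely many such neighbourhoods and take the smallest $p$ and $s$. The bound on $\rho_n$ for this $p$ follows from Lemma \ref{lem:renewal} and compactness.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Cancellation under the transfer operator}

For a finitely supported function $f$ on $\Z^d$, let
\[
T_nf(x):=\sum_af(a)Z^\theta((0,a),(n,x)).
\]
The operator $T_n$ is linear and preserves order, and $\E|T_nf|_1=|f|_1$ for $f\ge0$. In the next proposition it is essential that $c_0$ is fixed, although the supports may be of almost diffusive size. The margin $\kappa>1$ makes this possible.

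\begin{proposition}\label{prop:cancel}
For every compact $\Theta\subset\U$ there is $c_0>0$ with the following property. Let $\kappa>1$, let $n\ge n_0(\Theta,\kappa)$ and let $\theta\in\Theta$. If $\alpha_1,\alpha_2\ge0$ are supported in a common set of diameter at most $\sqrt n/\log^3n$, then
\[
\E\min\big\{|(T_n\alpha_1-\kappa T_n\alpha_2)^+|_1,\ |(T_n\alpha_2-T_n\alpha_1)^+|_1\big\}\le n^{-c_0}\min\{|\alpha_1|_1,|\alpha_2|_1\}.
\]
\end{proposition}

\begin{proof}
If $\alpha_1$ or $\alpha_2$ vanishes, both sides are zero. Otherwise put $\nu_i:=\alpha_i/|\alpha_i|_1$. After a translation we may assume that the common set contains $0$. Let $l:=\lfloor n^{1/4}\rfloor$, let $\bar T$ be defined like $T_n$ with $Z^\theta_{(l,n-l]}$ in place of $Z^\theta$, and put
\[
D:=\{x:|x-nv(\theta)|\le\tfrac12\sqrt n\log n\},\qquad g_i:=\1_D\,\bar T\nu_i.
\]

We first compare $T_n\nu_i$ with $g_i$. By \eqref{eq:bdg}, \eqref{eq:young}, \eqref{eq:mom} and convexity,
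\[
\sum_x\E|T_n\nu_i(x)-\bar T\nu_i(x)|^p\le C_0\sum_{k=l+1}^{n-l}\rho_k\rho_{n-k}\le Cn^{-\gamma}l^{1-\gamma}.
\]
We have $(\#D)^{1-1/p}\le Cn^{\gamma/p}\log^dn$. Using H\"older's inequality on $D$ and \eqref{eq:up} outside $D$, we obtain, for some $c_1>0$ depending only on $\Theta$ and all large $n$,
\begin{equation}\label{eq:L1}
\E|T_n\nu_i-g_i|_1\le Cl^{(1-\gamma)/p}\log^dn+C\e^{-c\log^2n}\le n^{-3c_1}.
\end{equation}

Next we compare $g_1$ with $g_2$. For $x\in D$,
\[
g_i(x)=\sum_{u,u'}T_l\nu_i(u)\;q^\theta_{n-2l}(u'-u)\;Z^\theta((n-l,u'),(n,x)).
\]
In every nonzero term, $|u'-u-x|\le\sqrt n/\log^3n+Cl$. By \eqref{eq:flat} the middle factor is $(1+o(1))q^\theta_{n-2l}(x)$, with a deterministic and uniform error. Hence $g_i=(1+o(1))|T_l\nu_i|_1\,g$, where $g$ is positive on $D$ and does not depend on $i$. For large $n$ it follows that
\begin{equation}\label{eq:rank}
\frac{g_1}{|g_1|_1}\le\sqrt\kappa\,\frac{g_2}{|g_2|_1},\qquad\frac{g_2}{|g_2|_1}\le\sqrt\kappa\,\frac{g_1}{|g_1|_1}.
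\end{equation}

Let $\pi_i:=T_n\nu_i/|T_n\nu_i|_1$ and
\[
\Delta:=\max\big\{|(\pi_1-\sqrt\kappa\,\pi_2)^+|_1,\ |(\pi_2-\sqrt\kappa\,\pi_1)^+|_1\big\}\le1.
\]
The variable $|T_n\nu_i|_1$ is a convex combination of copies of $W_n^\theta$. By \eqref{eq:mom} and Jensen's inequality, its moments of orders $p$ and $-s$ are bounded. Together with \eqref{eq:L1}, this shows that outside an event of probability at most $Cn^{-sc_1}$,
\[
|T_n\nu_i-g_i|_1\le n^{-2c_1}\quad\text{and}\quad|T_n\nu_i|_1\ge n^{-c_1},\qquad i=1,2.
\]
In that case $\big|\pi_i-g_i/|g_i|_1\big|_1\le2n^{-c_1}$, and so $\Delta\le Cn^{-c_1}$ by \eqref{eq:rank}. Therefore $(\E\Delta^{p'})^{1/p'}\le Cn^{-sc_1/p'}$, where $p':=p/(p-1)$.

Finally, write $T_n\alpha_i=M_i\pi_i$, so that $\|M_i\|_p\le C|\alpha_i|_1$. If $M_1\le\sqrt\kappa M_2$, then $|(T_n\alpha_1-\kappa T_n\alpha_2)^+|_1\le M_1\Delta$. Otherwise $|(T_n\alpha_2-T_n\alpha_1)^+|_1\le M_2\Delta$. In both cases the minimum in the statement is at most $\sqrt\kappa\min\{M_1,M_2\}\Delta$. H\"older's inequality proves the claim with $c_0:=sc_1/(2p')$.
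\end{proof}

\subsection{Proofs of Theorems \ref{thm:ratio}--\ref{thm:bi}}

The argument has three steps.

\noindent(i) Polynomial bounds on all partition functions (Lemma \ref{lem:crude}) force a polymer with a distant endpoint to pass, at time $n$, through a window of width $O(\sqrt{n\log n})$ (Lemma \ref{lem:straight}).

\noindent(ii) Iterating Proposition \ref{prop:cancel} shows that the Martin kernel is almost constant on every such window (Lemma \ref{lem:osc}).

\noindent(iii) These two facts give a uniform Cauchy estimate (Lemma \ref{lem:cauchy}), from which the theorems follow.

\medskip
In the four lemmas, $K$ is any compact subset of $\V$, $\delta\in(0,1/4]$, and
\[
\Lambda_n:=\{y\in\Z\times\Z^d:|y|\le n^{1/2-\delta}\}.
\]
Since $\V$ is open, we may apply an earlier lemma to a compact neighbourhood of $K$, and we do so without comment. Only countably many choices of the parameters are needed, so the null sets can be combined. We write $[x]$ for a lattice point nearest to $x\in\R^d$.

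\begin{lemma}\label{lem:crude}
For every $L$ there is a constant $M$ such that, almost surely, the following hold for all large $n$.
\begin{enumerate}
\item[(a)] $Z(y,z)\le n^M\E Z(y,z)$ whenever $|y|,|z|\le Ln$.
\item[(b)] $Z(y,z)\ge n^{-M}\E Z(y,z)$ whenever $y=(m,a)$ and $z=(n,x)$ satisfy $|m|\le n/2$, $|a|\le Ln$ and $(x-a)/(n-m)\in K$.
\end{enumerate}
The same inequalities hold for $Z^\theta$, simultaneously for all $\theta\in\R^d$.
\end{lemma}

\begin{proof}
The ratio $Z^\theta/\E Z^\theta$ does not depend on $\theta$. For a given pair $(y,z)$, (a) fails with probability at most $n^{-M}$. For (b), choose $\theta$ with $v(\theta)=(x-a)/(n-m)$. By \eqref{eq:neg} and \eqref{eq:low}, (b) fails with probability at most $n^{C-sM}$. There are $O(n^{2d+2})$ pairs, so the Borel--Cantelli lemma applies when $M$ is large.
\end{proof}

The chaining in the next proof is borrowed from Newman's straightness argument in first-passage percolation \cite{Ne}.

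\begin{lemma}\label{lem:straight}
There is a constant $A\ge1$ such that, almost surely, for all large $n$, all $y\in\Lambda_n$ and all $z=(N,x)$ with $N\ge n$ and $x/N\in K$,
\[
Q_{y,z}\big(|S_n-nx/N|>A\sqrt{n\log n}\big)\le2/n.
\]
\end{lemma}

\begin{proof}
Let $K'\subset\V$ be a compact neighbourhood of $K$. We claim that there is $A'$ such that, almost surely for all large $t$,
\begin{equation}\label{eq:onestep}
Q_{y,(N,x)}\big(|S_t-tx/N|>A'\sqrt{t\log t}\big)\le1/t
\end{equation}
for all $y\in\Lambda_t$, $t\le N\le2t$ and $x/N\in K'$. Choose $\theta$ with $v(\theta)=x/N$. The left side equals
\[
\frac1{Z^\theta(y,(N,x))}\sum_{|u-tx/N|>A'\sqrt{t\log t}}Z^\theta(y,(t,u))\,Z^\theta((t,u),(N,x)).
\]
By Lemma \ref{lem:crude}(b) and \eqref{eq:low}, the denominator is at least $t^{-C}$ for large $t$. By \eqref{eq:up}, the sum has mean at most $Ct^{-cA'^2}$. There are polynomially many triples $(y,N,x)$. So Markov's inequality and the Borel--Cantelli lemma prove the claim when $A'$ is large.

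Now let $t_i:=2^in$, and choose $I$ with $t_I\le N<2t_I$. Under $Q_{y,z}$, given the path from time $t$ onwards, the earlier part has law $Q_{y,(t,S_t)}$. We apply \eqref{eq:onestep} successively with $t=t_I,t_{I-1},\dots,t_0$. Outside an event of probability at most $\sum_i1/t_i\le2/n$, the velocity $S_t/t$ changes in total by at most
\[
A'\sum_i\sqrt{(\log t_i)/t_i}\le A\sqrt{(\log n)/n}.
\]
For large $n$ this bound also keeps the velocity in $K'$ at each step, which justifies the next application of \eqref{eq:onestep}.
\end{proof}

\begin{lemma}\label{lem:osc}
Let $\kappa>1$ and $B>0$. Almost surely, for all large $n$, all $y\in\Lambda_n$ and all $x\in\Z^d$ with $x/n\in K$,
\begin{equation}\label{eq:osc}
\max_{u\in D}R(y,(n,u))\le\kappa^4\min_{u\in D}R(y,(n,u)),\qquad D:=\{u:|u-x|\le B\sqrt{n\log n}\}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $n,y,x$, and choose $\theta$ with $v(\theta)=x/n$. Put $f_t(u):=Z^\theta(y,(t,u))$ and $g_t(u):=Z^\theta(0,(t,u))$. Then $f_n/g_n$ is a constant multiple of $R(y,(n,\cdot))$. For $\lambda>0$ define
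\[
\Phi_t:=\min\big\{|(f_t-\kappa\lambda g_t)^+|_1,\ |(\lambda g_t-f_t)^+|_1\big\}.
\]
We claim that for every integer $J\ge1$ and all large $n$, uniformly in $y$, $x$ and $\lambda$,
\begin{equation}\label{eq:super}
\E\Phi_n\le n^{-c_0J/2}+CJ(1+\lambda)\e^{-c\log^2n},
\end{equation}
where $c_0$ is given by Proposition \ref{prop:cancel} for $\Theta=v^{-1}(K)$.

Let $t_j:=\lfloor n^{1-\delta+\delta j/J}\rfloor$ for $0\le j\le J$. Fix $j<J$ and write $t=t_j$. Let $\alpha_1$ and $\alpha_2$ be the restrictions of $(f_t-\kappa\lambda g_t)^+$ and $(\lambda g_t-f_t)^+$ to the ball $\Gamma:=\{u:|u-tv(\theta)|\le\sqrt t\log n\}$. Their supports are disjoint. On the support of $\alpha_2$ we have $f_t-\kappa\lambda g_t\le-\kappa\alpha_2$. On the support of $\alpha_1$ we have $\lambda g_t-f_t\le-\alpha_1$. With $h:=(f_t+\lambda g_t)\1_{\Gamma^c}$ we therefore get
\begin{equation}\label{eq:signed}
f_t-\kappa\lambda g_t\le\alpha_1-\kappa\alpha_2+h,\qquad\lambda g_t-f_t\le\alpha_2-\alpha_1+h.
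\end{equation}
Since $|y|\le\sqrt t$, \eqref{eq:up} gives $\E|h|_1\le C(1+\lambda)\e^{-c\log^2n}$.

The functions $f_{t_{j+1}}$ and $g_{t_{j+1}}$ are the images of $f_t$ and $g_t$ under one copy of $T_k$, $k:=t_{j+1}-t_j$, which is independent of the environment up to time $t$. For large $n$ we have $k\ge\sqrt n$ and $k/t\ge\frac12n^{\delta/J}$. So $\Gamma$ has diameter at most $\sqrt k/\log^3k$. Apply this operator to \eqref{eq:signed}, and use Proposition \ref{prop:cancel} conditionally on the environment up to time $t$. This gives
\[
\E\Phi_{t_{j+1}}\le n^{-c_0/2}\,\E\Phi_{t_j}+C(1+\lambda)\e^{-c\log^2n}.
\]
As $\E\Phi_{t_0}\le\E|f_{t_0}|_1=1$ and $t_J=n$, we obtain \eqref{eq:super}.

By Lemma \ref{lem:crude} and \eqref{eq:low}, there is a constant $M$ such that, almost surely for large $n$ and for all $y$ and $x$ as in the statement, $f_n$ and $g_n$ take values in $[n^{-M},n^M]$ on $D$. Suppose that this holds and that \eqref{eq:osc} fails. Then some integer power $\lambda\in[n^{-2M},n^{2M}]$ of $\kappa$ satisfies
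\[
\min_Df_n/g_n\le\lambda/\kappa,\qquad\max_Df_n/g_n\ge\kappa^2\lambda.
\]
For this $\lambda$ we have $\Phi_n\ge(1-\kappa^{-1})n^{-3M}$. There are at most $n^C$ triples $(y,x,\lambda)$, and none of $C$, $M$, $c_0$ depends on $J$. If $J$ is large, \eqref{eq:super} and Markov's inequality show that the probability that this lower bound holds for some triple is summable in $n$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{lemma}\label{lem:cauchy}
Let $\kappa>1$. Almost surely, for all large $n$, all $y\in\Lambda_n$ and all $w\in K$,
\[
0<R(y,z)\le\kappa R(y,z')<\infty\qquad\text{for all }z,z'\in\mathcal C_n(w),
\]
where $\mathcal C_n(w):=\{(N,x):N\ge n,\ |x/N-w|\le2n^{-1/2}\}$.
\end{lemma}

\begin{proof}
Let $D$ be the ball of radius $2A\sqrt{n\log n}$ about $[nw]$, and let $z\in\mathcal C_n(w)$. By Lemma \ref{lem:straight}, both $Q_{y,z}(S_n\in D)$ and $Q_{0,z}(S_n\in D)$ are at least $1-2/n$. Splitting the paths at time $n$ gives
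\[
R(y,z)\,\frac{Q_{y,z}(S_n\in D)}{Q_{0,z}(S_n\in D)}=\sum_{u\in D}R(y,(n,u))\,Q_{0,z}(S_n=u\mid S_n\in D).
\]
The right side lies between the minimum and the maximum of $R(y,(n,\cdot))$ on $D$. Both are positive and finite by \eqref{eq:low}, and they do not depend on $z$. It remains to apply Lemma \ref{lem:osc} with $\kappa^{1/5}$ in place of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ratio}]
Let $\Theta\subset\U$ be compact and $K:=v(\Theta)$. For $\theta\in\Theta$, a sequence as in (i) eventually lies in $\mathcal C_n(v(\theta))$, whatever $n$ is. By Lemma \ref{lem:cauchy} with $\kappa\downarrow1$, the numbers $\log R(y,(n_k,x_k))$ form a Cauchy sequence. Its limit does not depend on the choice of $(n_k,x_k)$, and we call it $\log H_\theta(y)$. This proves (i). The function $R(\cdot,z)$ satisfies \eqref{eq:she} before the time of $z$, and the sum in \eqref{eq:she} is finite. So $H_\theta$ is a global solution.

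Passing to the limit in Lemma \ref{lem:cauchy}, we find that for all large $n$, all $y\in\Lambda_n$ and all $\theta,\theta'\in\Theta$,
\begin{align}
\kappa^{-1}\le H_\theta(y)/R(y,z)\le\kappa&\qquad\text{if }z\in\mathcal C_n(v(\theta)),\label{eq:HR}\\
\kappa^{-1}\le H_\theta(y)/H_{\theta'}(y)\le\kappa&\qquad\text{if }|v(\theta)-v(\theta')|\le n^{-1/2}.\label{eq:HH}
\end{align}
Continuity in $\theta$ follows from \eqref{eq:HH}.

For (ii), use \eqref{eq:HR} with $\kappa=2$, $\delta=1/4$, $n=\lceil|y|^4\rceil$ and $z=(n,[nv(\theta)])$. We have $R(y,z)/e_\theta(y)=Z^\theta(y,z)/Z^\theta(0,z)$. By Lemma \ref{lem:crude} and \eqref{eq:low}, this ratio lies in $[n^{-C},n^C]$ when $|y|$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1f1s}]
Fix an environment for which Theorem \ref{thm:ratio} and Lemma \ref{lem:crude} hold. Let $\theta\in\U$, $v:=v(\theta)$ and $L:=1+\max_{x\in\mathcal S}|x|$. Suppose that the functions $F_N\ge0$ satisfy
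\begin{equation}\label{eq:growth}
F_N(x)\le\e^{o(N)}e_\theta(N,x)\qquad\text{uniformly for }|x|\le LN.
\end{equation}
Fix $y$ and $\epsilon>0$. By Theorem \ref{thm:ratio}(i) there is $\epsilon'>0$ such that $|R(y,(N,x))-H_\theta(y)|\le\epsilon$ whenever $N$ is large and $|x/N-v|\le\epsilon'$. By Lemma \ref{lem:crude}(a), \eqref{eq:growth} and \eqref{eq:up}, the remaining $x$ make an exponentially small contribution to $U_NF_N(y)$ and to $U_NF_N(0)$. Hence there is $\epsilon''>0$ such that, for large $N$,
\begin{equation}\label{eq:attract}
|U_NF_N(y)-H_\theta(y)\,U_NF_N(0)|\le\epsilon\,U_NF_N(0)+\e^{-\epsilon''N}.
\end{equation}

For (i), take $F_N:=\e^{-N\varphi(\theta)}f$, which satisfies \eqref{eq:growth}. Keeping only the term $x=[Nv]$, and using Lemma \ref{lem:crude}(b) and \eqref{eq:low}, we get $U_NF_N(0)\ge\e^{-o(N)}$. Divide \eqref{eq:attract} by $U_NF_N(0)$, then let $N\to\infty$ and $\epsilon\to0$.

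For (ii), take $F_N:=H(N,\cdot)$, so that $U_NF_N(y)=H(y)$. Let $|x|\le LN$ and $a:=x-[Nv]$. Since $H\ge0$, Lemma \ref{lem:crude}(b) and \eqref{eq:low} give
\[
H(N,x)\le\frac{H(0,a)}{Z((0,a),(N,x))}\le\e^{\theta\cdot a+o(N)}N^Ce_\theta(N,[Nv])=\e^{o(N)}e_\theta(N,x).
\]
Thus \eqref{eq:growth} holds. Letting $N\to\infty$ and then $\epsilon\to0$ in \eqref{eq:attract} gives $H(y)=H(0)H_\theta(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
Fix an environment as in the previous proof. By Lemma \ref{lem:crude}(a) and Theorem \ref{thm:ratio}(ii), for large $n$ and all $x$,
\[
\mu_\theta(S_n=x)=Z(0,(n,x))H_\theta(n,x)\le n^Cq_n^\theta(x).
\]
By \eqref{eq:up} and the Borel--Cantelli lemma, $S_n/n\to v(\theta)$ $\mu_\theta$-a.s. In particular, the measures $\mu_\theta$ are distinct.

Let $\nu$ be a Gibbs measure and let $\mathcal T$ be the tail $\sigma$-field of the path. Consider a finite path from $0$ to $(m,a)$, with weight $\mathsf w$, and let $\mathcal A$ be the event that $S$ begins with it. By backward martingale convergence,
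\[
\nu(\mathcal A\mid\mathcal T)=\lim_{n\to\infty}\mathsf w\,R((m,a),(n,S_n))\qquad\nu\text{-a.s.}
\]
If $\theta\in\U$ and $v(\theta)$ is a limit point of $S_n/n$, Theorem \ref{thm:ratio}(i) identifies this limit as $\mathsf wH_\theta(m,a)=\mu_\theta(\mathcal A)$. There are countably many events $\mathcal A$, and they determine $\mu_\theta$. Hence, $\nu$-a.s.\ on $\mathcal E$, exactly one limit point $v(\theta)$ lies in $\V$, and $\nu(\cdot\mid\mathcal T)=\mu_\theta$.

The sequence $S_n/n$ is bounded and its increments tend to zero, so its set of limit points is connected. Since $\V$ is open, $v(\theta)$ is an isolated point of this set. Therefore $S_n/n\to v(\theta)$. Integrating over $\mathcal E\in\mathcal T$ proves (ii), and the uniqueness in (i) is a special case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bi}]
A check will mark objects built from the reflected environment $\check\omega(z):=\omega(-z)$, which has the same law as $\omega$. Reversing paths gives $Z(z,y)=\check Z(-y,-z)\,\omega(y)/\omega(z)$. For $\theta,\theta'\in\U$ and $a\in\Z^d$ put
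\[
G_{\theta',\theta}(a):=\frac{\omega(0,a)}{\omega(0)}\,\check H_{\theta'}(0,-a)\,H_\theta(0,a).
\]
Let $\nu$ be a bi-infinite Gibbs measure, $\mathcal T:=\bigcap_n\sigma(S_k:|k|\ge n)$ and $z_n:=(n,S_n)$. By backward martingale convergence,
\[
\nu(S_0=a\mid\mathcal T)=\lim_{n\to\infty}\frac{Z(z_{-n},(0,a))\,Z((0,a),z_n)}{Z(z_{-n},z_n)}\qquad\nu\text{-a.s.}
\]
Suppose that the velocities at $-\infty$ and $+\infty$ are $v(\theta')$ and $v(\theta)$. Then Theorem \ref{thm:ratio}(i), applied to $\omega$ and $\check\omega$, shows that this probability distribution on $\Z^d$ is proportional to $G_{\theta',\theta}$. So it suffices to prove that, almost surely,
\begin{equation}\label{eq:div}
\sum_aG_{\theta',\theta}(a)=\infty\qquad\text{for all }\theta,\theta'\in\U.
\end{equation}
By \eqref{A2}, $\omega(0,a)\ge1/|a|$ for all but finitely many $a$. Theorem \ref{thm:ratio}(ii) then gives $G_{\theta',\theta}(a)\ge|a|^{-C}\e^{(\theta-\theta')\cdot a}$ for large $|a|$. This proves \eqref{eq:div} when $\theta\ne\theta'$.

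Now let $\theta=\theta'$ belong to a compact set $\Theta\subset\U$. For each fixed $\theta$, \eqref{eq:ident} shows that almost surely $G_{\theta,\theta}(a)=X(a)/X(0)$, where
\[
X(a):=\omega(0,a)\,\check W_\infty^\theta(0,-a)\,W_\infty^\theta(0,a).
\]
The field $X$ is stationary, and its three factors are independent. By \eqref{eq:mom} and Fatou's lemma, $\E X(0)^p+\E X(0)^{-s}\le C$ uniformly on $\Theta$.

Fix an integer $L\ge1$. Given $r\ge1$, call $a$ \emph{heavy} if $\sum_{|u-a|\le r}X(u)\le4LX(a)$. Choose $\epsilon>0$ with $(d-\epsilon)p>d$, and let $\Gamma:=\{u:|u|\le r/2\}$. A heavy point of $\Gamma$ carries at least the fraction $1/(4L)$ of $\sum_\Gamma X$, so $\Gamma$ contains at most $4L$ heavy points. If one of them satisfies $X(a)\le r^{d-\epsilon}$, then $\sum_\Gamma X\le4Lr^{d-\epsilon}$. By stationarity and the inequalities of Markov and Jensen,
\[
\#\Gamma\cdot\p\big(0\text{ is heavy},\ X(0)\le r^{d-\epsilon}\big)\le4L\,\p\Big(\sum_\Gamma X\le4Lr^{d-\epsilon}\Big)\le Cr^{-s\epsilon}.
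\]
Also $\p(X(0)>r^{d-\epsilon})\le Cr^{-(d-\epsilon)p}$. Thus there is $c_2>0$, depending only on $\Theta$, such that
\begin{equation}\label{eq:heavy}
\sup_{\theta\in\Theta}\p\Big(\sum_{|a|\le r}G_{\theta,\theta}(a)\le4L\Big)\le Cr^{-d-c_2}.
\end{equation}

Choose $\delta\in(0,1/4]$ with $(1/2-\delta)(d+c_2)>d/2$, and put $r:=n^{1/2-\delta}$. Let $\Theta_n\subset\Theta$ be a set of $O(n^{d/2})$ points such that $v(\Theta_n)$ is an $n^{-1/2}$-net of $v(\Theta)$. Let $\mathcal B_n$ be the event that the inequality inside \eqref{eq:heavy} holds for some $\theta\in\Theta_n$. Then $\p(\mathcal B_n)\to0$, so almost surely $\mathcal B_n$ fails for infinitely many $n$. On the other hand, suppose that $\sum_aG_{\theta,\theta}(a)\le L$ for some $\theta\in\Theta$. Then \eqref{eq:HH} with $\kappa=2$, applied to $H$ and $\check H$, shows that $\mathcal B_n$ occurs for all large $n$. Hence almost surely there is no such $\theta$. Letting $L\to\infty$ and exhausting $\U$ by compact sets proves \eqref{eq:div}.
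\end{proof}

\end{document}
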